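\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Der}{Der}

\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Rounding valuations by means of formal arcs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Let $X$ be a normal complex variety of dimension $n>0$, and $\Delta$ an
effective $\mathbb R$-divisor such that $K_X+\Delta$ is
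$\mathbb R$-Cartier. The order of a function along a formal arc is an
integer, so families of arcs detect the {\it integral} valuations
$w=m\cdot\ord_F$, where $F$ is a prime divisor over $X$ and $m$ is a
positive integer. If $X$ is smooth and $\Delta=0$, the log discrepancy
$A(w)$ is the codimension of the family of arcs corresponding to $w$.
Thresholds, on the other hand, are extrema over the cone of all real
valuations. We show that any point of this cone can be rounded up to an
integral one at a cost of at most $n$, just as in $\mathbb R^n$ and
whatever the singularities of $X$ are. For the trivial valuation this is
Shokurov's conjecture \cite{Sh} that minimal log discrepancies do not
exceed the dimension, a proof of which was recently given by A.~Landi
\cite{L}. We do not use that result.

\begin{thm}\label{main}
Let $v$ be a valuation with $A(v)<\infty$, and $x$ a closed point of its
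center. Then there exists an integral valuation $w$ with center $x$ such
that
\[
 w(f)>v(f)\ \mbox{ for all nonzero } f\in\fm_x,
 \qquad A(w)\le A(v)+n.
\]
\end{thm}

\medskip

\noindent
{\bf A convention.} A {\it valuation} is a real valuation of
$\mathbb C(X)$ over $\mathbb C$, possibly trivial, which has a center on
$X$. The center is regarded as a closed subvariety. We write
$A=A_{X,\Delta}$ for the log discrepancy. Thus if $Y\to X$ is a
resolution and $K_Y+\Delta_Y$ is the pullback of $K_X+\Delta$, then
$A(v)=A_Y(v)-v(\Delta_Y)$, where $A_Y$ is defined in \cite{JM}. The
function $A$ is homogeneous of degree $1$.

\medskip

The theorem replaces asymptotic formulas by estimates in which the error
depends only on $n$. Musta\c t\u a \cite{Mu} expressed the log canonical
threshold through the growth rate of the dimensions of jet schemes. Our
first corollary bounds the error at each level separately.

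\begin{cor}\label{jets}
Suppose that $(X,\Delta)$ is log canonical. Let $\fa\ne0$ be an ideal
vanishing at a closed point $x$, and $c$ its log canonical threshold at
$x$. For an integer $m\ge0$ let $c_m$ be the infimum of $A(w)$ over the
integral valuations $w$ with center $x$ and $w(\fa)>m$. Then
\[
 c\,(m+1)\le c_m\le c\,m+n .
\]
In particular, let $X$ be smooth and $\Delta=0$, and let $d_m$ be the
dimension of the scheme of $m$-jets of $V(\fa)$ at $x$. Then
$(n-c)m\le d_m\le(n-c)(m+1)$.
\end{cor}

The lower bound for $c_m$ holds by the definition of $c$. For the upper
bound apply the theorem to the multiple $v$ of a valuation computing $c$
for which $v(\fa)=m$. In the smooth case $d_m=n(m+1)-c_m$ by \cite{ELM}.

\begin{cor}\label{delta}
Suppose that $(X,\Delta)$ is projective and klt. Let
$\delta=\inf A(v)/S(v)$ be the stability threshold of an ample line
bundle \cite{BJ}. For $B>n$ let $\delta_B$ be the same infimum taken over
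prime divisors of log discrepancy at most $B$. Then
$(1-n/B)\,\delta_B\le\delta\le\delta_B$.
\end{cor}

To see this, rescale $v$ so that $A(v)=B-n$. Then $A(w)\le B$, and
$S(w)\ge S(v)$ because $S$ is an average order of vanishing of sections.
The same argument applies to the $\alpha$-invariant.

\medskip

\noindent
{\bf Remark.}
The constant $n$ cannot be lowered. If $v$ is the monomial valuation on
$\mathbb A^n$ with integer weights $v_i\ge0$ and $x=0$, then every $w$ as
in the theorem has $A(w)\ge\sum(v_i+1)=A(v)+n$.

\medskip

\noindent
{\bf Example.}
For smooth $X$ the inequality $d_m\ge(n-c)m$ can be seen directly. Filter
the algebra $\mathbb C[z,z^{-1}]/(z-1)^{a+b+1}$ by giving weight $b+1$ to
$z$ and weight $a+1$ to $z^{-1}$. The associated graded algebra is
$\mathbb C[t_1,t_2]/(t_1t_2,t_1^{a+1},t_2^{b+1})$. So an $(a+b)$-jet
degenerates to an $a$-jet and a $b$-jet with a common origin. The
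dimension of the scheme of pointed maps to $(V(\fa),x)$ is upper
semicontinuous at the constant map, and this gives $d_{a+b}\le d_a+d_b$.
Hence $d_m/m\ge\lim d_j/j$, and the limit equals $n-c$ by \cite{Mu}.

Here a smooth curve acquired a node. For singular $X$ we will let a smooth
curve acquire a point with $r$ branches and $\delta$-invariant $r+o(r)$,
and then take the best branch.

\medskip

\noindent
{\bf Proof of Theorem \ref{main}.}
The case $n=1$ is clear, so let $n\ge2$, and let $X$ be affine. By
\cite{BCHM} there is a projective birational morphism $X'\to X$ such that
$X'$ is $\mathbb Q$-factorial and terminal and $K_{X'}$ is nef over $X$.
Write the pullback of $K_X+\Delta$ as $K_{X'}+\Delta'$. By the negativity
lemma $\Delta'\ge0$. Choose a closed point $x'$ over $x$ in the center of
$v$ on $X'$. If $w\ge v$ on $\cO_{X',x'}$ then $w(\Delta')\ge v(\Delta')$,
so the theorem for $(X',0)$ implies the theorem for $(X,\Delta)$. From now
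on $\Delta=0$, $X=\Spec R$ is terminal, $\kappa K_X\sim0$ for some
integer $\kappa>0$, and $\fm\subset R$ is the ideal of $x$. The values of
$A$ on integral valuations lie in the discrete set
$\kappa^{-1}\mathbb Z$. We will deduce the theorem from the following
statement.

\smallskip
\begin{itemize}
\item[$(*)$] {\it Let $\fa\subset R$ be an $\fm$-primary ideal with log
canonical threshold $c$, and let $s\ge0$. Then there is an integral
valuation $w$ with $w(\fa)>s$ and $A(w)\le cs+n$.}
\end{itemize}
\smallskip

Put $B=A(v)+n$ and $\fb_j=\{f\in\fm\mid v(f)\ge j\}$. We need an integral
$w$ such that $A(w)\le B$ and $w(\fb_j)>j$ for all integers $j\ge0$. Fix
$i\ge1$ and put $s=i!$, $\fb=\sum_{j=1}^i\fb_j^{s/j}$. Then $v(\fb)\ge s$,
so $\lct_x\fb\le A(v)/s$ (the zero ideal has threshold $0$). As
$N\to\infty$ the threshold of $\fb+\fm^N$ tends to $\lct_x\fb$. So $(*)$,
applied to $\fb+\fm^N$ with $N\gg0$, and discreteness give an integral
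$w_i$ such that $A(w_i)\le B$ and $w_i(\fb_j)>j$ for $0\le j\le i$.

To treat all $j$ at once take a resolution $Y\to X$ and use the following
facts \cite{ELM,FEI}. The generic point of an irreducible cylinder of
codimension $b$ in the arc space of $Y$, not dominating $Y$, defines an
integral valuation $w$ with $A_Y(w)\le b$. Conversely, every integral $w$
comes from such a cylinder of codimension $A_Y(w)$. Now
$A(w_i)=A_Y(w_i)+w_i(K_{Y/X})$ and $K_{Y/X}\ge0$, so $w_i(K_{Y/X})$ takes
some value $a$ infinitely often. Let $Z_i$ be the cylinder of arcs having
order $a$ along $K_{Y/X}$ and order $>j$ along $\fb_j$ for
$0\le j\le i$. Then $Z_{i+1}$ is closed in $Z_i$, and the irreducible
components of $Z_i$ of codimension $\le B-a$ form a nonempty finite set.
By K\"onig's lemma there is a nested sequence of such components. It
stabilizes because the codimensions are bounded. The generic point of its
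limit defines the required $w$.

\medskip

It remains to prove $(*)$. By \cite[\S2]{LX} the threshold of an
$\fm$-primary ideal on a klt germ is computed by a Koll\'ar component.
This is a prime divisor $E$ over $X$ with center $x$, and all we need to
know about it is the following. Put $R_j=\{f\in R\mid\ord_Ef\ge j\}$. Then
the graded algebra $\cR=\bigoplus_{j\in\mathbb Z}R_j\tau^{-j}$, where
$\deg\tau=-1$, is finitely generated, and the spectrum $X_0$ of
$\gr R=\cR/\tau\cR$ is a klt variety.

Let $\fs$ be the ideal of the union of $x$ and the singular locus of $X$.
Choose a log resolution $Y\to X$ of $\fa$ which is an isomorphism outside
$V(\fs)$, such that the preimage of $V(\fs)$ is a simple normal crossing
divisor with components $E_1=E,E_2,\ldots$. Put $A_i=A(\ord_{E_i})\ge1$
and $N_i=\ord_{E_i}\fa$, so $c=A_1/N_1$. Say that a tuple $\nu=(\nu_i)$
of nonnegative integers is {\it admissible} if the $E_i$ with $\nu_i>0$
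have a common point, and put
\[
 A(\nu)=\sum\nu_iA_i,\qquad N(\nu)=\sum\nu_iN_i,\qquad\lambda=s/N_1 .
\]
A monomial valuation on $Y$ with admissible weights $\nu\ne0$ is integral.
So it suffices to find an admissible $\nu$ such that
\begin{equation}\label{goal}
 N(\nu)>\lambda N_1,\qquad A(\nu)\le\lambda A_1+n .
\end{equation}

Choose a generically \'etale map
$\pi=(\pi_1,\ldots,\pi_n):X\to\mathbb A^n$. Let $J\in R$ be the ratio of
$(d\pi_1\wedge\ldots\wedge d\pi_n)^\kappa$ to a generator of
$\cO_X(\kappa K_X)$. Write $T_Y^{\log}$ for the sheaf of vector fields on
$Y$ tangent to all $E_i$. The determinants of the maps
$d\pi:T_Y\to\cO_Y^n$ and $d\pi:T_Y^{\log}\to\cO_Y^n$ have the divisors
\begin{equation}\label{jac}
 \kappa^{-1}\Div J+\sum(A_i-1)E_i
 \qquad\mbox{and}\qquad
 \kappa^{-1}\Div J+\sum A_iE_i .
\end{equation}
Fix a nonzero $h\in J\fs$ whose divisor on $Y$ is at least the second of
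these. Then $h$ kills the cokernels of both maps. Over $\Spec R[1/h]$ the
resolution is an isomorphism and $\pi$ is \'etale.

We also fix a finite set $\Sigma\subset R\setminus\{0\}$. It contains $h$
and some elements of $\fs$ whose initial forms generate the initial ideal
of $\fs$ in $\gr R$. In addition, take an affine open $Y_0\subset Y$
which meets $E$ and no other $E_i$, and on which $E$ has an equation.
Write this equation and a system of generators of the algebra $\cO(Y_0)$
as fractions, and include their numerators and denominators in $\Sigma$.
This has the following effect. If a homomorphism from $R$ to a discrete
valuation ring gives each $f\in\Sigma$ the order $\ord_Ef$, then its lift
to $Y$ has order $1$ along $E$ and order $0$ along the other $E_i$.

Next we choose a curve. Let $V=\Proj(\gr R)[t_1,t_2]$, where
$\deg t_1=\deg t_2=1$. The cone $X_0\times\mathbb A^2$ is klt, and
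$\mathbb G_m$ acts on it freely in codimension $1$. Therefore $V$ is klt
and $-K_V$ is ample \cite{K}. A theorem of W.~Ou \cite{O} says that on a
$\mathbb Q$-factorial log canonical projective variety with nef
anticanonical class, every torsion-free quotient of the tangent sheaf has
nonnegative degree on movable curves. Apply it to a small
$\mathbb Q$-factorialization of $V$. By the restriction theorem
\cite{Fl}, if $C\subset V$ is a general complete intersection curve of
high degree, then all quotients of $T_V|_C$ have nonnegative degree.

The curve $C$ misses any prescribed subset of codimension $2$. The initial
ideal of $\fs$ has codimension $\ge2$, because $R/(\fs+R_j)$ is a quotient
of $R/(\fs+\fm^j)$ and so has length $O(j^{n-2})$. Thus we may assume that
$C$ misses the zero locus of this ideal, the locus $t_1=t_2=0$, and the
singular locus of $V$. We obtain an ample line bundle $L=\cO(1)|_C$ and a
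graded homomorphism
\begin{equation}\label{graded}
 \gr R\to\bigoplus_jH^0(C,L^j).
\end{equation}
Put $\cA=\bigoplus_{j\in\mathbb Z}L^j$. The map $\Spec_C\cA\to X_0$ lands
in the smooth locus. For general $C$ the initial forms of the elements of
$\Sigma$ go to nonzero sections, and those of $\Sigma\cap\fs$ go to
sections without common zeros. Let $\cT$ be the vector bundle on $C$
formed by the derivations $\gr R\to\cA$ of degree $0$. The Euler sequence
\[
 0\to\cO_C\to\cT\oplus L\oplus L\to T_V|_C\to0
\]
shows that all quotients of $\cT$ have nonnegative degree. Hence
$\cT\otimes L$ is ample \cite{H}.

All these data are defined over a finitely generated subring of
$\mathbb C$. By generic flatness and the openness of smoothness and
ampleness, a general closed fiber inherits the properties listed above of
the resolution, the filtration, $\pi$, $J$, $h$, $\Sigma$, the map
(\ref{graded}), and $\cT\otimes L$. (Of the filtration we need only that
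$\cR$ is finitely generated, $R_1=\fm$, $\fa\subset R_{N_1}$, and
$R_j\cO_Y\subset\cO_Y(-jE)$.) The numbers $A_i$, $N_i$ and the set of
admissible tuples do not change, and (\ref{goal}) involves nothing else.
{\it So for the rest of the proof the ground field is
$k=\overline{\mathbb F}_p$.}

Let $g$ be the genus of $C$. Replace $C$ by the source of the $k$-linear
Frobenius morphism of degree $p^a$, and pull back $L$, $\cT$, and
(\ref{graded}). The genus is still $g$, while $d=\deg L$ becomes as large
as we please.

\begin{lemma}\label{cone}
For $a\gg0$ there is a homomorphism
$\psi=\sum\psi_j:R\to\prod_{j\ge0}H^0(C,L^j)$ which respects the
filtrations and induces (\ref{graded}).
\end{lemma}

\noindent
{\bf Proof.} By ampleness there is $\eta>0$, independent of $a$, such that
all invertible quotients of the pulled back bundle $\cT\otimes L$ have
degree $\ge\eta p^a$. If $\eta p^a>2g-2$, Serre duality gives
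$H^1(C,\cT\otimes L^i)=0$ for all $i\ge1$.

We construct compatible graded $k[\tau]$-homomorphisms
$\cR\to H^0(C,\cA[\tau]/\tau^{i+1})$, starting from (\ref{graded}) for
$i=0$. The flat morphism $\Spec\cR\to\Spec k[\tau]$ is smooth at the
smooth points of $X_0$. So the homomorphism for $i-1$ can be lifted over
each affine open subset of $C$, and the degree-preserving part of a lift
is again a lift. The graded lifts form a torsor under $\cT\otimes L^i$,
so a global one exists. The limit of the components of degree $0$ is
$\psi$.
\hfill\qedsymbol

\medskip

Choose $\mu>\lambda$ so that the interval $(\lambda A_1+n,\mu A_1+n]$
contains no point of $\kappa^{-1}\mathbb Z$, and choose an integer
$b>\mu$. Put $r=\lceil d/(b-\mu)\rceil$ and $m=br-d$. Then $m/r\ge\mu$.
As $d\to\infty$ we have $r,m\to\infty$ and $m/r\to\mu$. So we can fix $a$
such that Lemma \ref{cone} applies, $r,m>2g$, and (\ref{goal}) follows
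from the inequalities
\begin{equation}\label{goal2}
 N(\nu)\ge\frac mr\,N_1,\qquad
 A(\nu)\le\frac mr\,A_1+\frac{r-1+g}{r}\,n .
\end{equation}

Let $H$ be a line bundle of degree $r$ on $C$. Both $H$ and
$H^b\otimes L^{-1}$ are very ample. Choose general sections $z$ of
$H^b\otimes L^{-1}$ and $\eps$ of $H$. Their zeros $P_1,\ldots,P_m$ and
$Q_1,\ldots,Q_r$ are simple and distinct, and the initial forms of the
elements of $\Sigma$ vanish at none of them. Put
\[
 S=\prod_{i\ge0}H^0(C,H^i),\qquad
 I_j=\prod_{i\ge0}H^0\bigl(C,H^i(-jP_1-\ldots-jP_m)\bigr),
\]
and define $\varphi:R\to S$ by $\varphi(f)=\sum z^j\psi_j(f)$. Then
$\varphi(R_j)\subset I_j$. The ring $S$ is the completed local ring at the
vertex of a normal cone of dimension $2$. We regard $\Spec S$ as a family
of curves over $k[[\eps]]$. We keep the letters $h$, $J$ for
$\varphi(h)$, $\varphi(J)$.

Consider first the special fiber $\bar S=S/\eps S$. Evaluation at
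$Q_1,\ldots,Q_r$ embeds it into $k[[t]]^r$, where $t$ records the degree.
Since $H^1(C,H^i)=0$ for $i\ge1$, the cokernel has dimension $r-1$ in
degree $0$, dimension $g$ in degree $1$, and vanishes in higher degrees.
Thus $\varphi$ gives $r$ arcs $\gamma_\beta:R\to k[[t]]$, and
$\gamma_\beta(h)\ne0$ because $h\in\Sigma$. It follows that $S/hS$ and
$S/JS$ are finite free $k[[\eps]]$-modules. The latter has rank
$\kappa e$, where
\[
 e=\sum_{\beta=1}^re_\beta,\qquad
 e_\beta=\kappa^{-1}\ord_t\gamma_\beta(J).
\]

Now consider the generic fiber. Put $K=k((\eps))$. The ring
$S_K=S[1/\eps]$ is a Dedekind domain and $h\ne0$ in it, so $\varphi$ lifts
to $\tilde\varphi:\Spec S_K\to Y$. The point $P_\alpha$ defines a prime
$\fp_\alpha$ of $S_K$ with residue field $K$, and the order of a series
$\sum s_i\in S$ at $\fp_\alpha$ equals $\min_i\ord_{P_\alpha}s_i$. We
claim that
\begin{equation}\label{contact}
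 \tilde\varphi^*E=\fp_1+\ldots+\fp_m,\qquad
 \tilde\varphi^*E_i=0\ \mbox{ for }i\ne1 .
\end{equation}
At $\fp_\alpha$ this holds because $\varphi(f)$ has order $\ord_Ef$ for
all $f\in\Sigma$. The initial forms of the elements of $\Sigma\cap\fs$
have no common zeros on $C$, so the ideal generated by $\psi(\fs)$
contains $H^0(C,L^j)$ for $j\gg0$. Hence $\varphi(\fs)S$ contains the
linear system $z^jH^0(C,L^j)$, whose only base points are the $P_\alpha$.
So the other points of $\Spec S_K$ do not map to $V(\fs)$, and
(\ref{contact}) is proved.

\medskip

We now deform $\varphi$ in finitely many directions. Choose $l\ge2$ such
that $t^lk[[t]]^r\subset h\bar S$. Let $u_1,\ldots,u_\rho\in S$ lift a
basis of the part of $\bar S$ of degree $<l$. Then
\begin{equation}\label{rho}
 \rho=rl-(r-1+g),
\end{equation}
and by Nakayama's lemma the $u_j$ generate $S/hS$ over $k[[\eps]]$.
Introduce $n\rho$ unknowns $y=(y_{ij})$. Since $\pi$ is \'etale where
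$h\ne0$, there is a unique homomorphism $\Phi:R\to S[1/h][[y]]$ which is
congruent to $\varphi$ modulo $y$ and satisfies
\[
 \Phi(\pi_i)=\varphi(\pi_i)+\sum_jy_{ij}u_j .
\]
We impose the equations
\begin{equation}\label{eqs}
 \Phi(f)\equiv0\mbox{ mod }I_j\qquad\mbox{for all }j\ge0,\ f\in R_j .
\end{equation}
They have the following meaning. The $k[[\eps]]$-module $S/I_j$ embeds
into $k[[\eps]]^{mj}$, so it is free, and $S/hS$ is free. Hence
$M_j=S[1/h]/I_j$ is free. The coordinates of the image of $\Phi(f)$ in
$M_j[[y]]$ with respect to a basis of $M_j$ are elements of
$k[[\eps,y]]$. Let $\Lambda$ be the quotient of $k[[\eps,y]]$ by all
these elements. They vanish at $y=0$, so $(y)$ is a prime ideal of
$\Lambda$ with quotient $k[[\eps]]$. We will estimate
$\dim\Lambda/\eps\Lambda$ from below on the generic fiber and from above
on the special fiber.

\begin{lemma}\label{lower}
$\dim\Lambda/\eps\Lambda\ge n\rho-e-mA_1$.
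\end{lemma}

\noindent
{\bf Proof.} Denote the right-hand side by $D$. It suffices to construct a
continuous surjection $K[[y]]\to K[[\zeta_1,\ldots,\zeta_D]]$ which kills
the equations (\ref{eqs}). Indeed, then $(y)$ has height $\ge D$ in
$\Lambda$, so $\dim\Lambda\ge D+1$.

Use $d\pi$ to identify the module of sections of
$\tilde\varphi^*T_Y^{\log}$ with a submodule $T\subset S_K^n$. It contains
$hS_K^n$, and by (\ref{jac}) and (\ref{contact}) its codimension over $K$
equals $e+mA_1$. The $K$-span $U$ of the $u_j$ has dimension $\rho$ and
maps onto $S_K/hS_K$. Therefore $T+U^n=S_K^n$ and $\dim_K(T\cap U^n)=D$.

Put $B_i=K[[\zeta]]/(\zeta)^{i+1}$. We construct compatible deformations
$\varphi_i:\Spec(S_K\otimes_KB_i)\to Y$ of $\varphi_0=\tilde\varphi$ with
two properties:
\begin{itemize}
\item[(a)] the subscheme $\varphi_i^{-1}(E)$ is defined by the ideal
$I_1S_K\otimes B_i$;
\item[(b)] $\pi\varphi_i-\pi\varphi_0\in U^n\otimes(\zeta)$.
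\end{itemize}
Suppose that $\varphi_{i-1}$ is given. Extensions satisfying (a) exist
locally: take \'etale coordinates on $Y$ one of which defines $E$, write
its pullback as a unit times a generator of $I_1S_K$, and lift the unit
and the other coordinates. These extensions form a torsor under
$\tilde\varphi^*T_Y^{\log}\otimes(\zeta)^i/(\zeta)^{i+1}$ on an affine
scheme, so a global one exists. Since $T+U^n=S_K^n$, it can be corrected
so that (b) holds. For $i=1$ we take the trivial deformation shifted by
$\sum\zeta_j\theta_j$, where the $\theta_j$ form a basis of $T\cap U^n$.

Property (b) defines series $y_{ij}(\zeta)$. By the choice of $\varphi_1$
their linear parts span all linear forms in $\zeta$, so the homomorphism
$K[[y]]\to K[[\zeta]]$ is surjective. By \'etaleness it takes $\Phi(f)$
to $\varphi_i^*f$ modulo $(\zeta)^{i+1}$. If $f\in R_j$ then $f$ vanishes
to order $j$ along $E$, so $\varphi_i^*f\in I_jS_K\otimes B_i$ by (a).
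Thus (\ref{eqs}) holds.
\hfill\qedsymbol

\begin{lemma}\label{upper}
There are admissible tuples $\nu^1,\ldots,\nu^r$ such that
$N(\nu^\beta)\ge mN_1/r$ for all $\beta$ and
$\dim\Lambda/\eps\Lambda\le nrl-e-\sum_\beta A(\nu^\beta)$.
\end{lemma}

\noindent
{\bf Proof.} Let $\bar\Lambda$ be a domain which is a quotient of
$\Lambda/\eps\Lambda$ of the same dimension, and $F$ its field of
fractions. A nonzero section of $H^i$ has $ir$ zeros, so the image of
$I_j$ in $k[[t]]^r$ is divisible by $t^{\lceil jm/r\rceil}$. For an
Artinian quotient $B$ of $\bar\Lambda$ the series $\Phi$ gives a
homomorphism $R\to\bar S[1/h]\otimes B=B((t))^r$. By (\ref{eqs}) it maps
$R_j$ into $t^{\lceil jm/r\rceil}B[[t]]^r$. In the limit we get
deformations $\Gamma_\beta:R\to\bar\Lambda[[t]]$ of the arcs
$\gamma_\beta$ such that
\begin{equation}\label{order}
 \Gamma_\beta(R_j)\subset t^{\lceil jm/r\rceil}\bar\Lambda[[t]],
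 \qquad
 \Gamma_\beta(\pi_i)=\gamma_\beta(\pi_i)+\sum_jy_{ij}u_{j\beta}.
\end{equation}
Here the $u_{j\beta}\in k[t]$ are the components of $u_j$ mod $\eps$, and
they have degree $<l$.

Fix $\beta$. By Weierstrass preparation $\Gamma_\beta(h)$ is a unit times
a distinguished polynomial $q\in\bar\Lambda[t]$ of degree
$\ord_t\gamma_\beta(h)\le l$. It is divisible by $t$ because $h\in R_1$.
Since $\bar\Lambda[[t]]/(q^i)=\bar\Lambda[t]/(q^i)$, we have a
homomorphism
\begin{equation}\label{complete}
 \bar\Lambda[[t]]\to\hat\cO:=\varprojlim F[t]/(q^i)=\prod_\xi\hat\cO_\xi,
\end{equation}
where $\xi$ runs over the zeros of $q$ in $\mathbb A^1_F$ and
$\hat\cO_\xi$ is the completed local ring. The image of $h$ in
$\hat\cO_\xi$ is nonzero, so $\Spec\hat\cO_\xi\to X$ lifts to $Y$. Let
$\nu^\beta_i$ be the order along $E_i$ of the lift at $\xi=0$. The tuple
$\nu^\beta$ is admissible. The number $N(\nu^\beta)$ is the order of
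$\fa\subset R_{N_1}$ at $\xi=0$, so it is at least $mN_1/r$ by
(\ref{order}).

Take the pullback of $T_Y^{\log}$ at $\xi=0$ and the pullbacks of $T_Y$ at
the other $\xi$. Let $T_\beta\subset\hat\cO^n$ be the image of their
product under $d\pi$. It contains $q\hat\cO^n$. The Weierstrass polynomial
of $\Gamma_\beta(J)$ has degree $\kappa e_\beta$ and divides $q$, so
$\dim_F\hat\cO/\Gamma_\beta(J)\hat\cO=\kappa e_\beta$. Since all
$A_i\ge1$, it follows from (\ref{jac}) that the codimension of $T_\beta$
over $F$ is at least $e_\beta+A(\nu^\beta)$. The space $F[t]_{<l}$ of
polynomials of degree $<l$ maps onto $\hat\cO/q\hat\cO$. Therefore
\begin{equation}\label{tangent}
 \dim_F\bigl(T_\beta\cap F[t]_{<l}^n\bigr)\le nl-e_\beta-A(\nu^\beta).
\end{equation}

Let $\theta\in\Der_k(\bar\Lambda)$. It acts coefficientwise on
$\bar\Lambda[[t]]$ and on $F[t]$. It takes $(q^{i+1})$ into $(q^i)$, so it
acts on $\hat\cO$ and on each $\hat\cO_\xi$, compatibly with
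(\ref{complete}). Composing $\theta$ with the lift at $\xi$ we get a
section of the pullback of $T_Y$. Since $\theta(t)=0$, the derivation
$\theta$ preserves all ideals of $\hat\cO_0=F[[t]]$. So at $\xi=0$ this
section belongs to the pullback of $T_Y^{\log}$. Applying $d\pi$ and using
(\ref{order}) we see that
\[
 \Bigl(\sum_j\theta(y_{ij})u_{j\beta}\Bigr)_{1\le i\le n}
 \in T_\beta\cap F[t]_{<l}^n .
\]
If these vectors vanish for all $\beta$ then all $\theta(y_{ij})$ vanish,
because the $u_j$ are linearly independent mod $\eps$, and hence
$\theta=0$. So the rank of $\Der_k(\bar\Lambda)$ is at most the sum over
$\beta$ of the numbers (\ref{tangent}). This rank equals
$\log_p[F:F^p]=\dim\bar\Lambda$, because $\bar\Lambda$ is a complete local
domain with perfect residue field.
\hfill\qedsymbol

\medskip

Comparing Lemmas \ref{lower} and \ref{upper} and using (\ref{rho}) we get
\[
 \sum_{\beta=1}^rA(\nu^\beta)\le mA_1+(r-1+g)\,n .
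\]
So one of the tuples $\nu^\beta$ satisfies (\ref{goal2}). This proves
$(*)$ and the theorem.
\hfill\qedsymbol

\medskip

\noindent
{\bf Remark.} The ring $\Lambda$ is a variant, for a degenerating curve,
of the finite-dimensional model of the formal neighborhood of an arc due
to Grinberg and Kazhdan \cite{GK}. The idea of following all the zeros of
the Jacobian by means of its Weierstrass polynomial $q$ is taken from
Drinfeld's proof \cite{D}. It is the reason why the term $e$, over which
we have no control, is the same in Lemmas \ref{lower} and \ref{upper}.
Raising the degree of a curve by Frobenius while keeping its genus is
Mori's device \cite{Mo}. Getting a sharp constant by breaking off many
pieces at once is modeled on the form of bend-and-break found by
Jovinelly, Lehmann, and Riedl \cite{JLR}. Li and Zhou \cite{LZ} used
orbifold rational curves to prove Shokurov's bound for isolated Fano cone
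singularities, whereas the proof of the general bound in \cite{L} rests on
motivic integration over Artin stacks. Theorem \ref{main} bounds the loss
$A(w)-A(v)$ for every $v$. It does not produce multiples of $v$ for which
the loss is small, and it does not prove Shokurov's ascending chain
condition for minimal log discrepancies.

\end{document}
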